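\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Kbar}{\overline{K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Arithmetic surfaces with prescribed finite fundamental group}
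\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F35; Secondary 11G30, 12E25, 14H30}
\keywords{Arithmetic surfaces; \'etale fundamental groups; specialization.}

\begin{abstract}
We prove that every finite group is the \'etale fundamental group of a regular projective arithmetic surface over $\ZZ$ with a section, whose genus may be any sufficiently large integer. Over an arbitrary number field, we determine all fundamental groups of regular arithmetic surfaces with finite geometric part. The main tool is a specialization theorem which controls all \'etale covers of a regular model at once.
\end{abstract}
\maketitle

\section{Statement of the main result}

Which finite groups are \'etale fundamental groups of regular schemes, proper and flat over $\ZZ$, of a given dimension? In dimension one, this is the open problem of finding a number field whose maximal unramified extension has a prescribed Galois group. Its analogue for maximal unramified $p$-extensions was solved by Ozaki \cite{Ozaki}. Over an algebraically closed field, Serre \cite{Serre} showed that every finite group is the fundamental group of a smooth projective surface. Here we answer the arithmetic question in dimension two.

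By a \emph{curve} over a field we mean, unless singularities are mentioned, a smooth, projective and geometrically connected one. An \emph{arithmetic surface} over the ring of integers $\cO_K$ of a number field $K$ is a flat projective $\cO_K$-scheme whose generic fiber is a curve. Its \emph{genus} is the genus of that curve.

\begin{theorem}
\label{thm:main}
Let $G$ be a finite group. For every sufficiently large integer $g$, there are infinitely many regular arithmetic surfaces $\cX$ over $\ZZ$ of genus $g$, with pairwise non-isomorphic geometric generic fibers, such that $\cX(\ZZ)\neq\emptyset$ and
\[
\pi_1(\cX)\cong G.
\]
\end{theorem}

Katz and Lang \cite{KL} proved that the fundamental group of a regular arithmetic surface has finite abelianization. Simply connected arithmetic surfaces were constructed by Ihara \cite{Ihara}, building on work of Harbater \cite{Harbater}, and by Bost \cite{Bost}. Bost and Charles \cite[Section 9.3]{BC} gave a criterion for the group to be finite, together with a bound on its order. They also asked whether the group can be infinite for a surface over $\ZZ$ with a section. Chenal \cite{Chenal} has recently shown that it can; see also the related work of Keller and Pagano \cite{KP} and of Steklov \cite{Steklov}. To our knowledge, it was not known which finite groups occur.

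Obtaining $G$ as a \emph{quotient} of $\pi_1(\cX)$ only requires carrying out Serre's construction over $\ZZ$. The difficulty is to exclude all other covers. For a curve varying in a pencil, Hilbert's irreducibility theorem can exclude the unwanted covers up to any given degree, but its exceptional set depends on that degree. Theorem \ref{thm:spec} below removes this dependence. As in \cite{Harbater} and \cite{Ihara}, the decisive step is to show that an algebraic power series with integral coefficients is rational. Our surfaces are obtained by resolving singularities, so we need no Bertini theorem over $\ZZ$ such as the conditional one in \cite[Section 5]{Poonen}.

Section \ref{sec:numberfields} treats arbitrary number fields. There we show that every extension of $\pi_1(\Spec\cO_K)$ by a finite group occurs, whether it is split or not.

\section{Technical tools}

Let $R$ be the ring of integers of a number field or of a finite extension of $\QQ_p$, and let $C$ be a curve over its fraction field. A \emph{model} of $C$ is a flat projective $R$-scheme with generic fiber $C$. It is \emph{semistable} if its geometric fibers are reduced and have at most ordinary double points. Every model is dominated by a regular one, and regular models stay regular under completion and unramified extension of $R$; see \cite[Section 8.3]{Liu}. We write $\pi_1(R)$ for $\pi_1(\Spec R)$, and all homomorphisms of profinite groups are continuous.

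\begin{lemma}
\label{lem:models}
Let $\cC$ be a regular or semistable model of $C$. Then $\pi_1(C)\to\pi_1(\cC)$ is surjective, and its kernel does not depend on $\cC$.
\end{lemma}

\begin{proof}
Surjectivity holds because $\cC$ is normal. Any two regular models are dominated by a third, and a morphism between regular models induces an isomorphism on $\pi_1$ by purity of the branch locus \cite[X, 3.4]{SGA1}. The minimal desingularization of a semistable model is a morphism whose geometric fibers are points or chains of projective lines \cite[Corollary 10.3.25]{Liu}. A proper surjective morphism with connected and simply connected geometric fibers induces an isomorphism on $\pi_1$ \cite[IX, 6.11]{SGA1}, and the lemma follows.
\end{proof}

For a curve $C$ over a number field $K$, with regular model $\cC$, put
\[
\Delta(C)=\operatorname{im}\bigl(\pi_1(C_{\Kbar})\to\pi_1(\cC)\bigr).
\]
This is a topologically finitely generated normal subgroup of $\pi_1(\cC)$. Suppose that $C$ has a $K$-point. Then $\pi_1(C)=\pi_1(C_{\Kbar})\rtimes\Gal(\Kbar/K)$. The point extends to a section of $\cC$, so the second factor maps to $\pi_1(\cC)$ through $\pi_1(\cO_K)$. Hence
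\begin{equation}
\label{eq:semidirect}
\pi_1(\cC)=\Delta(C)\rtimes\pi_1(\cO_K).
\end{equation}

We will bound $\Delta(C)$ for curves in families of the following kind.

\begin{definition}
A \emph{nodal family} over $K$ consists of a smooth surface $W$ over $K$, a flat projective morphism $f\colon W\to\Aff^1_K=\Spec K[t]$ and a section $\sigma$ of $f$, such that all geometric fibers of $f$ are integral and have at most ordinary double points.
\end{definition}

Given a nodal family, let $U\subset\Aff^1_K$ be the dense open set over which $f$ is smooth. For $T\in U(K)$, write $W_T$ for the fiber and put $\pi=\pi_1(W_{T,\Kbar})$, with base point $\sigma(T)$. For every field $L$ between $K$ and $\Kbar$, the homotopy sequence
\begin{equation}
\label{eq:homotopy}
1\to\pi\to\pi_1(f^{-1}(U)_L)\to\pi_1(U_L)\to1
\end{equation}
is exact and is split by $\sigma$ \cite[XIII, 4.3 and 4.4]{SGA1}. In particular, $\pi_1(U_L)$ acts on $\pi$.

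\begin{lemma}
\label{lem:coinv}
The natural map $\pi\to\pi_1(W_{\Kbar})$ identifies $\pi_1(W_{\Kbar})$ with the largest quotient of $\pi$ on which $\pi_1(U_{\Kbar})$ acts trivially.
\end{lemma}

\begin{proof}
We may work over $\CC$. The map $\pi_1(f^{-1}(U))\to\pi_1(W)$ is surjective. As the singular fibers are irreducible, its kernel is normally generated by one meridian around each of them. Since $f\circ\sigma=\mathrm{id}$, the section meets each fiber transversally at a smooth point. The meridians can therefore be taken to be the images under $\sigma$ of the standard generators of $\pi_1(U)$. So the kernel is the normal closure of $\sigma_*\pi_1(U)$, and we conclude by \eqref{eq:homotopy}.
\end{proof}

\begin{theorem}
\label{thm:spec}
Let $(W,f,\sigma)$ be a nodal family over a number field $K$. For all $T\in\ZZ$ outside a set of density zero, the fiber $W_T$ is smooth and the surjection $\pi_1(W_{T,\Kbar})\to\Delta(W_T)$ factors through $\pi_1(W_{\Kbar})$.
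\end{theorem}

For the proof, we need to deform covers of $W_T$ over $p$-adic discs whose radii depend neither on the cover nor on $T$. We achieve this by deforming the model. Let $\fp$ be a prime of $K$, let $A$ be the completion of $\cO_K$ at $\fp$, and let $F$ be the fraction field of $A$. Denote by $\Lambda$ the localization of $A[[u]]$ at the prime ideal $(u)$. This is a discrete valuation ring with residue field $F$, and $F[u]\subset\Lambda\subset F[[u]]$.

\begin{definition}
Let $T$ and $N\ge1$ be integers with $T\in U(K)$. The pair $(T,N)$ is \emph{good at $\fp$} if there is a projective $A[[u]]$-scheme $\cV$ with a section such that:
\begin{itemize}
\item[i)] over $\Lambda$, the scheme $\cV$ with its section is isomorphic to the pullback of $(W,\sigma)$ along $t\mapsto T+Nu$;
\item[ii)] the $A$-scheme $\cV_0\subset\cV$ defined by $u=0$ is a regular or semistable model of $W_{T,F}$.
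\end{itemize}
\end{definition}

The next lemma is a statement of Krasner type. For related local constancy results, compare \cite{Kisin}.

\begin{lemma}
\label{lem:good}
For every $\varepsilon>0$ there is an $N\ge1$ such that the integers $T$ for which $(T,N)$ is good at all primes of $K$ have lower density at least $1-\varepsilon$.
\end{lemma}

\begin{proof}
For some $N_0\geq 1$, the family extends to a flat projective family with a section over the affine line over $\cO_K[1/N_0]$. Semistability of the fibers is an open condition on the base, and it holds over $\Aff^1_K$. After enlarging $N_0$, it therefore holds everywhere. Pulling back this family shows that every pair $(T,N)$ with $T\in U(K)$ is good at all $\fp\nmid N_0$.

It remains to deal with finitely many primes, and for these we prove the following.

\smallskip
\emph{Claim.} Let $\fp$ lie above $p$, and let $\tau\in\ZZ_p\cap U(F)$. There is a $k$ such that $(T,N)$ is good at $\fp$ whenever $T\equiv\tau$ and $N\equiv0$ modulo $p^k$.
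\smallskip

The claim implies the lemma. Indeed, for each $p\mid N_0$ we can choose a compact open subset $\Omega_p\subset\ZZ_p$, of measure as close to $1$ as we wish, which lies in $U(K_\fp)$ for all $\fp\mid p$. By compactness, a single $k$ works for all integers $T\in\Omega_p$ and all $\fp\mid p\mid N_0$. Then take $N=N_0^k$ and apply the Chinese remainder theorem.

To prove the claim, we first choose suitable coordinates. Fix an embedding $W_F\subset\PP^n\times\Aff^1_F$ and a regular model $\cC$ of $W_\tau$ over $A$, with special fiber $\sum m_iE_i$. Let $D$ be the closure in $\cC$ of a hyperplane section of $W_\tau$. The kernel of the intersection matrix $(E_i\cdot E_j)$ is spanned by $(m_i)$ \cite[Theorem 9.1.23]{Liu}, so its image over $\QQ$ is the hyperplane $\sum m_ix_i=0$. Since $\sum m_i\,D\cdot E_i>0$, there is a vertical $\QQ$-divisor $D'$ with $(D+D')\cdot E_i>0$ for all $i$. Then $D+D'$ is ample. Choose $d$ such that $d(D+D')$ is a very ample divisor and such that the forms of degree $d$ surject onto $H^0(W_\tau,\cO(d))$. Lift an $A$-basis of $H^0(\cC,d(D+D'))$ to forms of degree $d$, and complete it to a basis of all such forms by adding forms which vanish on $W_\tau$. This basis defines a new embedding $W_F\subset\PP^m\times\Aff^1_F$, for which the closure of $W_\tau$ in $\PP^m_A$ is $\cC$.

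Let $\mathcal{H}$ be the universal family over the Hilbert scheme of $\PP^m_A$ for the Hilbert polynomial of $W_\tau$. It is a projective $A$-scheme, and it represents flat families of closed subschemes with this polynomial together with a section. The pair $(W_F,\sigma)$ defines a morphism $h\colon\Aff^1_F\to\mathcal{H}$. The model $\cC$ and the closure of $\sigma(\tau)$ define an $A$-point of $\mathcal{H}$ extending $h(\tau)$. As $A$ is local, this point lies in an affine open subscheme $\Spec B$. Let $b_1,\dots,b_s$ generate the $A$-algebra $B$. The rational functions $\beta_i=h^*b_i\in F(t)$ are regular on the Zariski neighborhood $h^{-1}(\Spec B)$ of $\tau$, and $\beta_i(\tau)\in A$. For $k$ large, this neighborhood contains $\tau+p^k\ZZ_p$, and we have
\[
\beta_i(\tau+p^kv)=\beta_i(\tau)+\sum_{j\ge1}c_{ij}v^j,
\qquad c_{ij}\in p^2A,\quad \lim_{j\to\infty}c_{ij}=0 .
\]
For $(T,N)$ as in the claim, substitute $v=p^{-k}(T-\tau+Nu)\in\ZZ_p[u]$. This gives
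\begin{equation}
\label{eq:cong}
\beta_i(T+Nu)\in\beta_i(\tau)+p^2A[[u]].
\end{equation}
So the homomorphism $B\to\Lambda$ which classifies the pullback of $(W,\sigma)$ along $t\mapsto T+Nu$ takes values in $A[[u]]$. It defines a flat projective $A[[u]]$-scheme $\cV$ with a section, and i) holds.

By \eqref{eq:cong}, the flat $A$-schemes $\cV_0$ and $\cC$ agree modulo $p^2$. At a closed point $x$, the local rings of both have dimension two. Their cotangent spaces are the same, because $p^2\in\mathfrak{m}_x^2$. Hence $\cV_0$ is regular, which is ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spec}]
Let $M\geq 0$ bound the absolute values of all complex conjugates of the points of $\Aff^1(\Kbar)\setminus U(\Kbar)$. By Lemma \ref{lem:good}, it suffices to prove the assertion for an integer $T$ under the assumption that, for some $N$,
\begin{equation}
\label{eq:assumption}
(T,N)\text{ is good at all primes of }K\qquad\text{and}\qquad |T|>M+N.
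\end{equation}
Let $\cC$ be a regular model of $W_T$, and write $\Delta=\Delta(W_T)$. Since $\Delta$ is topologically finitely generated, its open characteristic subgroups have trivial intersection. Let $\Gamma$ be the quotient of $\Delta$ by one of them, and let $\varphi\colon\pi\to\Gamma$ be the natural map. By Lemma \ref{lem:coinv}, we have to show that $\varphi$ is fixed by $\pi_1(U_{\Kbar})$.

\smallskip
\emph{Step 1: a power series attached to $\varphi$.} The group $\pi_1(\cO_K)$ acts on $\Gamma$ through \eqref{eq:semidirect}. The kernel of this action is $\pi_1(\cO_L)$ for a finite extension $L/K$ which is unramified at all primes. The map $\Delta\to\Gamma$ extends to a homomorphism on $\pi_1(\cC_{\cO_L})=\Delta\rtimes\pi_1(\cO_L)$ which is trivial on the second factor. Thus $\varphi$ comes from a $\Gamma$-torsor $Y\to W_{T,L}$ which extends to the regular model $\cC_{\cO_L}$ and is trivial over the point $\sigma(T)$. As $L/K$ is unramified, \eqref{eq:assumption} also holds for the family $W_L$.

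The set $\Hom(\pi,\Gamma)$ is finite, so the stabilizer of $\varphi$ in $\pi_1(U_L)$ is open. It corresponds to a connected finite \'etale cover $H\to U_L$ with a distinguished geometric point $z$ above $T$. We must show that this cover has degree one. Since $Y$ is trivial over $\sigma(T)$, the group $\Gal(\Kbar/L)$, acting through the point $T$, fixes $\varphi$. Hence $z\in H(L)$.

Put $u=(t-T)/N$, which is a local parameter of $H$ at $z$. Choose a primitive element $\xi$ of the function field of $H$ over $L(u)$ which is integral over $\cO_L[u]$. It is a regular function on $H$. Let
\[
\widehat\xi=\sum_{j\ge0}a_ju^j\in L[[u]]
\]
be its Taylor expansion at $z$.

\smallskip
\emph{Step 2: the $a_j$ are algebraic integers.} Fix a prime of $L$. Let $A$, $F$ and $\Lambda$ be the associated rings, and let $\cV$ be as in the definition of a good pair. By Lemma \ref{lem:models}, the torsor $Y_F$ extends to $\cV_0$. For a proper scheme over a complete noetherian local ring, restriction to the closed fiber is an equivalence on finite \'etale covers \cite[IX, 1.10]{SGA1}. Since $\cV$ and $\cV_0$ have the same closed fiber, $Y_F$ extends further to a $\Gamma$-torsor $\mathcal{Y}\to\cV$.

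Pull back $\mathcal{Y}$ along the section of $\cV$. The result is a torsor over $A[[u]]$ whose restriction to $u=0$ has an $F$-point, and hence an $A$-point. By Hensel's lemma, this torsor is trivial.

Restricting to $\Lambda$, we obtain a $\Gamma$-torsor on $W_\Lambda=W\times_{\Aff^1_K}\Spec\Lambda$ which extends $Y_F$ and is trivial along $\sigma$. Choose an $L$-embedding $\Kbar\to\overline{F}$, and use it to identify $\pi$ with $\pi_1(W_{T,\overline{F}})$. The exact sequence $\pi\to\pi_1(W_\Lambda)\to\pi_1(\Lambda)\to1$ of \cite[X, 1.4]{SGA1} maps to \eqref{eq:homotopy}, compatibly with $\sigma$. Therefore $\pi_1(W_\Lambda)=\pi\rtimes\pi_1(\Lambda)$, where $\pi_1(\Lambda)$ acts through $\pi_1(U_L)$. Our torsor gives a homomorphism from this group to $\Gamma$ which is $\varphi$ on the first factor and trivial on the second. So $\pi_1(\Lambda)$ fixes $\varphi$. This means that $\Spec\Lambda\to U_L$ lifts to a morphism $\Spec\Lambda\to H$ which sends the closed point to $z$.

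The induced map $\cO_{H,z}\to\Lambda\subset F[[u]]$ is a local homomorphism of $L[u]$-algebras, so it is the Taylor expansion. Thus $\widehat\xi$ lies in $\Lambda$, and hence in the fraction field of $A[[u]]$. It is also integral over $A[[u]]$, which is normal. Consequently $\widehat\xi\in A[[u]]$. As the prime was arbitrary, $a_j\in\cO_L$ for all $j$.

\smallskip
\emph{Step 3: the archimedean places.} Fix an embedding $L\to\CC$, and put $\rho=(|T|-M)/N>1$. The disc $|u|<\rho$ lies in $U(\CC)$. The covering $H(\CC)\to U(\CC)$ therefore has a holomorphic section through $z$ over this disc, and $\widehat\xi$ has radius of convergence at least $\rho$. It follows that $a_j\to0$ under every complex embedding of $L$. For large $j$, the norm of the algebraic integer $a_j$ then has absolute value less than $1$, so $a_j=0$. Hence $\xi\in L[u]$, and $H\to U_L$ has degree one.
\end{proof}

We now construct the families to which Theorem \ref{thm:spec} will be applied. The first step is the construction of Godeaux and Serre \cite[Section 20]{Serre}, arranged so that the action is free in every characteristic. No regularity is asked of the integral model.

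\begin{proposition}
\label{prop:godeaux}
Let $G$ be a finite group. There are a projective $\ZZ$-scheme $\cS$ and a $G$-torsor $\widetilde{\cS}\to\cS$ with the following properties.
\begin{itemize}
\item[i)] The generic fiber $S=\cS_\QQ$ is a smooth surface with a rational point.
\item[ii)] The manifold $\widetilde{\cS}(\CC)$ is connected and simply connected. In particular, the torsor identifies $\pi_1(S(\CC))$ with $G$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $r=8|G|-1$. Let $G$ act on $\PP^r_\ZZ$ by permuting the coordinates $x_0,\dots,x_r$ in eight free orbits. Let $\Sigma\subset\PP^r_\ZZ$ be the union of the fixed loci of the nontrivial elements. Such an element has at most $(r+1)/2$ cycles on the coordinates, so over any field its eigenspaces have dimension at most $(r+1)/2$. The fibers of $\Sigma$ over $\Spec\ZZ$ thus have dimension at most $(r-1)/2$, and
\[
\dim\Sigma\le(r+1)/2<r-2 .
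\]
The section $e=(1:0:\dots:0)$ is disjoint from $\Sigma$.

We choose inductively $G$-invariant integral forms $F_1,\dots,F_{r-2}$ of positive degree which vanish along $e$. Suppose that $F_1,\dots,F_j$ have been chosen. The set $\Sigma_j=\Sigma\cap\{F_1=\dots=F_j=0\}$ is $G$-stable and disjoint from $e$. By homogeneous prime avoidance, some form in the ideal $(x_1,\dots,x_r)$ vanishes at no generic point of $\Sigma_j$. Let $F_{j+1}$ be the product of its $G$-translates. Then $\dim\Sigma_{j+1}<\dim\Sigma_j$ unless $\Sigma_j$ is empty. So $F_1,\dots,F_{r-2}$ have no common zero on $\Sigma$.

Next we perturb these forms to make the generic fiber smooth. Let $V_d$ be the $\QQ$-vector space of invariant forms of degree $d$ which vanish on $\Sigma_\QQ$ and on the orbit $Ge$. The line bundle $\cO(|G|)$ descends to an ample line bundle on $\PP^r_\QQ/G$. Twisted by any large power of it, the ideal sheaf of the reduced image of $\Sigma_\QQ\cup Ge$ is globally generated. Moreover, the quotient map is \'etale outside $\Sigma_\QQ$. So if $d$ is a large multiple of $|G|$, the elements of $V_d$ have no common zero outside $\Sigma_\QQ\cup Ge$, and their differentials at $e$ span the cotangent space. Replacing the $F_j$ by powers, we may assume that they all have such a degree $d$.

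For $(P_j)\in V_d^{r-2}$, consider the subscheme of $\PP^r_\QQ$ given by
\begin{equation}
\label{eq:ci}
F_1+P_1=\dots=F_{r-2}+P_{r-2}=0 .
\end{equation}
It contains $Ge$ and misses $\Sigma_\QQ$. The pairs $(x,(P_j))$ which satisfy \eqref{eq:ci} with $x\notin\Sigma_\QQ\cup Ge$ form an affine bundle over $\PP^r_\QQ\setminus(\Sigma_\QQ\cup Ge)$. This is a smooth variety of dimension $2+\dim V_d^{r-2}$. By generic smoothness, \eqref{eq:ci} is smooth of dimension two away from $Ge$ for general $(P_j)$. The same holds along $Ge$, because the differentials of the equations at $e$ are then independent.

The integral forms in $V_d$ which are divisible by all primes below vertical components of $\Sigma$ vanish on all of $\Sigma$. They form a lattice of full rank, which is Zariski dense. We can therefore choose the $P_j$ in this lattice so that \eqref{eq:ci} is a smooth surface. Let $\widetilde{\cS}\subset\PP^r_\ZZ$ be defined by the same equations. It misses $\Sigma$, so it is a $G$-torsor over the projective scheme $\cS=\widetilde{\cS}/G$. The image of $e$ is a rational point of $S$. Finally, $\widetilde{\cS}(\CC)$ is a smooth complete intersection surface, so it is connected and simply connected by the Lefschetz hyperplane theorem.
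\end{proof}

\begin{proposition}
\label{prop:pencil}
Let $S$ be a smooth, projective, geometrically connected surface over $\QQ$ with a rational point and with $H_1(S(\CC),\QQ)=0$. For every sufficiently large $g$, there are a nodal family $(W,f,\sigma)$ over $\QQ$ and a morphism $W\to S$ with the following properties.
\begin{itemize}
\item[i)] The smooth fibers of $f$ have genus $g$, and each geometric isomorphism class occurs only finitely often among them.
\item[ii)] The map $\pi_1(W(\CC))\to\pi_1(S(\CC))$ is an isomorphism.
\end{itemize}
\end{proposition}

\begin{proof}
We first find a very ample divisor of genus $g$ on a blow-up of $S$. Let $P\in S(\QQ)$, let $D$ be a very ample divisor, and put $\delta=D^2$. By Bertini's theorem, there is a curve $B\in|3D|$ over $\QQ$ which passes through $P$. Let $\gamma$ be its genus. The members of $|dD|$ have arithmetic genus
\[
g_d=1+\tfrac12(d^2\delta+d\,K_S\cdot D),
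\]
and $g_d-g_{d-1}=d\delta+O(1)$. Let $d\geq 1$ be minimal with $g_d\ge g+2\gamma+1$, and put $k=g_d-g$ and $a=\lfloor d/2\rfloor-1$. Then $2\gamma+1\le k\le d\delta+O(1)$. For $g$ large, we therefore have $a\ge3$ and $3a\delta-k\ge2\gamma$, and the restriction map $H^0(S,aD)\to H^0(B,aD)$ is surjective.

The divisor $kP$ on $B$ is very ample. It is thus equivalent to a reduced effective divisor $Z$, defined over $\QQ$, which does not contain $P$. In the exact sequence
\[
0\to\cO_S((a-3)D)\to\mathcal{I}_Z(aD)\to\cO_B(aD-Z)\to0,
\]
the outer terms are globally generated, and every section of the last term lifts. Hence $\mathcal{I}_Z(aD)$ is globally generated, and so is $\mathcal{I}_{Z\cup P}((a+1)D)$. Let $S'$ be the blow-up of $S$ along $Z\cup P$, with exceptional divisors $E_Z$ and $E_P$. On $S'$, the divisor $aD-E_Z$ is then base point free, and $(a+2)D-E_Z-E_P$ is very ample. Since $d\ge2a+2$, the divisor
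\[
D'=dD-2E_Z-E_P
\]
is very ample. By adjunction, its members have arithmetic genus $g_d-k=g$. It embeds $E_P$ as a line.

A general pencil in $|D'|$ is a Lefschetz pencil whose axis misses this line \cite[Section 2.1]{Voisin}. Choose such a pencil over $\QQ$, and blow up its base points to obtain $\overline{W}\to\PP^1_\QQ$. The line $E_P$ gives a section $\sigma$. Choose the coordinate $t$ so that the fiber at infinity is smooth, and let $W$ be the complement of that fiber.

The vanishing cycles generate the kernel of $H_1(W_t(\CC),\QQ)\to H_1(S'(\CC),\QQ)$ for a smooth fiber $W_t$, and they are conjugate up to sign under monodromy \cite[Sections 2.3 and 3.2]{Voisin}. Here the target is zero and $g>0$. So there is at least one singular fiber, and every vanishing cycle is nonzero in homology, hence non-separating. The singular fibers are therefore irreducible, and $W$ is a nodal family.

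For $g\ge2$, the fibers of $\overline{W}$ are stable curves, some smooth and some singular. The moduli map $\PP^1\to\overline{M}_g$ is thus non-constant, which gives i). The map $\pi_1(W(\CC))\to\pi_1(\overline{W}(\CC))=\pi_1(S(\CC))$ is surjective, and its kernel is normally generated by a meridian around the fiber at infinity. This meridian can be taken inside $\sigma(\CC)\subset W(\CC)$, where it is contractible. This gives ii).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

\begin{proof}
With a view to Section \ref{sec:numberfields}, we work over an arbitrary number field $K$ until the last step. Let $\widetilde{\cS}\to\cS$ be the $G$-torsor of Proposition \ref{prop:godeaux}. As $\pi_1(S(\CC))=G$ is finite, Proposition \ref{prop:pencil} applies to $S$. For every large $g$, it provides a nodal family $W$ of genus $g$ and a morphism $W\to S$ which identifies $\pi_1(W_{\Kbar})$ with $G$.

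Let $T\in\ZZ$ lie outside the exceptional set of Theorem \ref{thm:spec} for the family $W_K$, and put $C=W_{T,K}$. Choose any model $\cC'$ of $C$, and let $\cC$ be a regular model which dominates the closure of the graph of $C\to S$ in $\cC'\times_\ZZ\cS$. Then $C\to S$ extends to a morphism $\cC\to\cS$. Pulling back $\widetilde{\cS}$ gives a homomorphism $\chi\colon\pi_1(\cC)\to G$. By construction, the composite
\[
\pi_1(C_{\Kbar})\longrightarrow\Delta(C)\xrightarrow{\ \chi\ }G
\]
is the natural map to $\pi_1(W_{\Kbar})=G$. It is surjective by Lemma \ref{lem:coinv}. By Theorem \ref{thm:spec}, its kernel has trivial image in $\Delta(C)$. So $\chi$ maps $\Delta(C)$ isomorphically onto $G$. The point $\sigma(T)$ extends to a section of $\cC$, and \eqref{eq:semidirect} now shows that $\chi$ and the structure morphism induce an isomorphism
\begin{equation}
\label{eq:product}
\pi_1(\cC)\cong G\times\pi_1(\cO_K),\qquad\text{under which }\Delta(C)=G\times1 .
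\end{equation}

For $K=\QQ$, the second factor is trivial by Minkowski's theorem, so $\cX=\cC$ has fundamental group $G$. There are infinitely many admissible $T$. By Proposition \ref{prop:pencil} i), they give infinitely many geometric isomorphism classes of curves.
\end{proof}

\begin{remark}
The word ``regular'' in Theorem \ref{thm:main} cannot be replaced by ``smooth over $\ZZ$'', since a smooth arithmetic surface over $\ZZ$ has genus zero \cite{Fontaine}. Our curves have semistable reduction outside a finite set of primes which depends only on $G$ and $g$. We do not claim semistability at the remaining primes.
\end{remark}

\section{Number fields other than $\QQ$}
\label{sec:numberfields}

Let $\cX$ be a regular arithmetic surface over $\cO_K$. Since its generic fiber is geometrically connected, the map $\pi_1(\cX)\to\pi_1(\cO_K)$ is surjective. We call the kernel the \emph{geometric part} of $\pi_1(\cX)$. For $K\neq\QQ$ the base may have a nontrivial, even infinite, fundamental group, so one can ask for more than a prescribed geometric part: one can prescribe the whole group extension. When the geometric part is finite, there is no restriction on it.

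\begin{theorem}
\label{thm:extensions}
Let $K$ be a number field, and let $q\colon\Pi\to\pi_1(\cO_K)$ be a surjection of profinite groups with finite kernel. Then there are a regular arithmetic surface $\cX$ over $\cO_K$ and an isomorphism $\pi_1(\cX)\cong\Pi$ which identifies the natural map $\pi_1(\cX)\to\pi_1(\cO_K)$ with $q$.
\end{theorem}

\begin{proof}
Choose an open normal subgroup $\Pi_0\subset\Pi$ with $\Pi_0\cap\ker q=1$, and put $G=\Pi/\Pi_0$. The natural map $\Pi\to G\times\pi_1(\cO_K)$ is injective. Its image contains $1\times q(\Pi_0)$ and is therefore open.

By Section \ref{sec:proof}, there is a regular arithmetic surface $\cC$ over $\cO_K$ which satisfies \eqref{eq:product}. Let $\cX\to\cC$ be the connected finite \'etale cover which corresponds to the open subgroup $\Pi$. Then $\cX$ is regular, flat and projective over $\cO_K$, and $\pi_1(\cX)=\Pi$ compatibly with the maps to $\pi_1(\cO_K)$. Since $q$ is surjective, the group $\Delta(\cC_K)=G\times1$ acts transitively on the cosets of $\Pi$. Hence the generic fiber of $\cX$ is geometrically connected.
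\end{proof}

\begin{remark}
If $q$ has no continuous section, then the generic fiber of $\cX$ has no $K$-point, because such a point would extend to a section of $\cX$. So one cannot require $\cX(\cO_K)\ne\emptyset$ in Theorem \ref{thm:extensions}.
\end{remark}

\end{document}
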